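\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{NN}[thm]{}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\phi}{\varphi}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\JS}{\mathcal{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\af}{\alpha}
\newcommand{\bt}{\beta}
\newcommand{\ep}{\epsilon}
\newcommand{\dt}{\delta}
\newcommand{\Ka}{\overline{K}_1}
\newcommand{\Kb}{K^{\flat}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\id}{id}

\title{A conjugacy theorem for aperiodic automorphisms\\ of finite simple $\mathcal Z$-stable $C^*$-algebras}
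\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A$ be a unital separable simple nuclear $\JS$-stable $C^*$-algebra which has a trace and satisfies the UCT. We show that two aperiodic automorphisms of $A$ are strongly outer conjugate if and only if they are asymptotically unitarily equivalent and the $A$-central states on their crossed products form equivariantly isomorphic convex sets over $T(A)$. We assume neither the Rokhlin property nor strong outerness, and the trace simplex is arbitrary. When the trace is unique, the second invariant reduces to Connes' outer period and obstruction, and all combinations of the two invariants occur. In particular, Connes' invariants classify the aperiodic automorphisms of the Jiang--Su algebra, and of every UHF algebra, up to outer conjugacy.
\end{abstract}

\section{Introduction}

Automorphisms $\af$ and $\bt$ of a unital $C^*$-algebra $A$ are outer conjugate if
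\begin{equation}\label{oc}
\af=\Ad u\circ\sigma\circ\bt\circ\sigma^{-1}
\end{equation}
for a unitary $u\in A$ and some $\sigma\in\Aut(A)$. They are strongly outer conjugate if $\sigma$ can be taken strongly asymptotically inner. Kishimoto \cite{K2,K3} obtained (\ref{oc}) for asymptotically unitarily equivalent automorphisms with the Rokhlin property on simple $A\T$-algebras of real rank zero, and Matui \cite{M} did so for tracial rank zero. Lin \cite{L2} treated unital separable simple nuclear $C^*$-algebras of tracial rank at most one which satisfy the UCT. For automorphisms with the Rokhlin property, he proved that strong outer conjugacy is the same as asymptotic unitary equivalence. He also proved that $\|u-1\|$ can be made arbitrarily small when the asymptotic unitary equivalence is strong.

The Rokhlin property requires projections, and later work replaces it by strong outerness, as in Sato's theorem for the Jiang--Su algebra $\JS$ \cite{Sa}. Gardella \cite{G2} has now classified the strongly outer amenable actions of groups with the Haagerup property, including $\Z$, on all unital stably finite classifiable $C^*$-algebras, by equivariant $KK$-theory and traces.

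For Kirchberg algebras, Nakamura's theorem \cite{Nak} needs only aperiodicity, which means that no nonzero power is inner. In the presence of traces this is much weaker than strong outerness, since powers may become inner in tracial representations. The closest result in this direction is due to Nawata \cite{Naw}. He classified the aperiodic automorphisms of the Razak--Jacelon algebra by Connes' invariants. He did the same for automorphisms $\af\otimes\id_B$, where $\af$ is an aperiodic automorphism of a UHF algebra $B$ of infinite type. This leaves three questions. 1) Is there a conjugacy theorem for all aperiodic automorphisms of a unital stably finite classifiable $C^*$-algebra? 2) What takes the place of Connes' invariants when there are many traces? 3) Which values of the invariants occur?

We answer the first two questions together. Let $S(\af)$ be the set of states $\phi$ on $A\rtimes_\af\Z$ with $\phi(ax)=\phi(xa)$ for $a\in A$ and $x\in A\rtimes_\af\Z$. It carries actions of $\T$ and $\Z$ and maps onto $T(A)$. Theorem \ref{MT} says that, for $A$ as in the abstract, \emph{aperiodic automorphisms $\af$ and $\bt$ are strongly outer conjugate if and only if they are asymptotically unitarily equivalent and $S(\af)\cong S(\bt)$.} For strongly outer $\af$ one has $S(\af)=T(A)$. In that case we also get $\|u-1\|$ arbitrarily small under Lin's condition, so both parts of his theorem are special cases. The advance over \cite{G2} is the removal of strong outerness for actions of $\Z$. We answer the third question when the trace is unique (Theorem \ref{Ex}). For UHF algebras this removes from Nawata's theorem both the factor $\id_B$ and the restriction to infinite type. His theorem on the Razak--Jacelon algebra, which is not unital, is not covered here.

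The proof is an Evans--Kishimoto intertwining \cite{EK}, so we must write certain almost central unitaries approximately as $v\af(v)^*$. As in \cite{Naw}, the problem is split into a tracial part and a part in the trace-kernel ideal. In the ideal, an obstruction comes from determinants. We cancel it by a much more central unitary, which is Lin's idea \cite{L2}; here that unitary is supplied by the classification of embeddings in \cite{CGSTW}. What remains is handled by a stability lemma that needs no Rokhlin towers and no bound on the length of a homotopy. The tracial part is solved orbit by orbit with Connes' theorems and assembled by the local-to-global principle of Szab\'o and Wouters \cite{SW}. That principle applies because equivariant $\JS$-stability is automatic, by the recent preprints \cite{O,G1}. This last input is not needed when $A$ has finitely many extremal traces.

Section 2 fixes notation and states the results we quote. Section 3 contains the homotopy lemmas and Section 4 the stability lemma. Section 5 treats $S(\af)$ and the tracial part. The conjugacy theorem is proved in Section 6. Section 7 constructs automorphisms with prescribed invariants, and Section 8 gives the resulting classification.

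\section{Preliminaries}

Throughout, $A$ is a unital separable simple nuclear $\JS$-stable $C^*$-algebra which satisfies the UCT and has $T(A)\ne\emptyset$. It has stable rank one and strict comparison \cite{R}. We write $\Ad u(a)=uau^*$ and $\|a\|_2=\sup_{\tau\in T(A)}\|a\|_{2,\tau}$, where $\|a\|_{2,\tau}=\tau(a^*a)^{1/2}$. The letter $D$ denotes either $A$ or $\C1_A$. The letters $F,G,H$ denote finite subsets of $A$.

\begin{df}
Automorphisms $\af,\bt$ are \emph{asymptotically unitarily equivalent} if $\Ad u(t)\circ\af\to\bt$ pointwise for a continuous path of unitaries $(u(t))_{t\ge0}$. They are \emph{strongly} so if one can take $u(0)=1$. The automorphisms equivalent to $\id_A$ in these senses are called (strongly) asymptotically inner. Each of the two classes is a normal subgroup of $\Aut(A)$.

We call $\af$ \emph{strongly outer} if, for all $k\ne0$ and all $\af^k$-invariant $\tau\in T(A)$, the extension of $\af^k$ to $\pi_\tau(A)''$ is outer. The Rokhlin property implies strong outerness, which implies aperiodicity.
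\end{df}

\begin{df}\label{dS}
Let $U=U_\af$ be the canonical unitary of $A\rtimes_\af\Z$, with $UaU^*=\af(a)$. Let $S(\af)$ be the weak* compact convex set of states $\phi$ on $A\rtimes_\af\Z$ which are \emph{$A$-central}: $\phi(ax)=\phi(xa)$ for $a\in A$ and all $x$. The group $\T$ acts on $S(\af)$ by the dual action, and $\Z$ acts by $\phi\mapsto\phi\circ\Ad U$. An \emph{isomorphism} $\Lambda:S(\af)\to S(\bt)$ is an affine homeomorphism which intertwines both actions and satisfies $(\Lambda\phi)|_A=\phi|_A$.

For a unitary $x$ put $c_0(x)=1$ and $c_k(x)=x\af(x)\cdots\af^{k-1}(x)$, so that $(xU)^k=c_k(x)U^k$. Identifying $U_{\Ad x\circ\af}$ with $xU_\af$ gives an isomorphism $S(\Ad x\circ\af)\cong S(\af)$, which we treat as an equality. For $a\in A$ and a unitary $w$ put
$$|a|_k=\sup_{\phi\in S(\af)}|\phi(aU^k)|,\qquad P^k_w(a)=\tfrac12\big(a+wa\af^k(w)^*\big).$$
The Cauchy--Schwarz inequality and $A$-centrality give
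\begin{equation}\label{semi}
|\phi(aU^k)|\le\|a\|_{2,\phi|_A},\qquad |a|_k\le\|a\|_2,\qquad |P^k_w(a)|_k=|a|_k .
\end{equation}
\end{df}

\begin{df}
A unitary $x\in A$ is \emph{$(F,\dt)$-connected} if there is a path of unitaries $x(t)$ from $1$ to $x$ with $\|[x(t),a]\|<\dt$ for all $t$ and all $a\in F$. It is \emph{$(F,\dt)$-small} if in addition $\|x-1\|_2<\dt$. A sequence $(x_n)$ is \emph{$D$-connected} if, for all $F\subset D$ and $\dt>0$, $x_n$ is $(F,\dt)$-connected for large $n$.
\end{df}

\begin{NN}\label{seq}
Put $A_\infty=\ell^\infty(A)/c_0(A)$. Let $J\subset A_\infty$ be the ideal given by the sequences with $\|x_n\|_2\to0$, and put $A^\infty=A_\infty/J$. Automorphisms of $A$ act on these algebras coordinatewise. We use the diagonal argument known as Kirchberg's $\ep$-test \cite[Lemma 3.1]{KR}, and the following facts. Here $Y\subset A_\infty$ is separable and self-adjoint.

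(S1) Given $\af$, there is an $\af$-invariant positive contraction in $J\cap Y'$ which acts as a unit on any prescribed separable subset of $J$. The map $A_\infty\cap Y'\to A^\infty\cap Y'$ is onto. See \cite{KR} and \cite[Proposition 2.4]{G2}.

(S2) Every unitary in $A^\infty\cap Y'$ is the image of $e^{ih}$ for some self-adjoint $h\in A_\infty\cap Y'$ with $\|h\|\le\pi$. This follows from (S1) and \cite[Proposition 2.1]{CETW}, whose hypothesis holds by \cite{CETWW}.

(S3) Every tracial state of $A_\infty$ vanishes on $J$ \cite[Proposition 4.16]{CGSTW}.
\end{NN}

\begin{lem}\label{comp}
Let $e\in J\cap A'$ be a positive contraction, and let $b,b_0\in A$ be positive of norm one with $bb_0=b_0$. There is $r\in A_\infty$ with $r^*r=e$, $br=r$ and $er=0$. Consequently an element of $A_\infty$ is full if its image in $A^\infty$ is full.
\end{lem}

\begin{proof}
Choose a positive contraction $e'\in J\cap A'$ with $e'e=e$, and put $f=(1-e')b_0$. Then $bf=f$ and $ef=0$. Lift $e,f$ to positive contractions $e_n,f_n$. Since $\|f_n-b_0\|_2\to0$ and $A$ is simple, the dimension function values $d_\tau((f_n-\frac12)_+)$ have a positive lower bound for large $n$, uniformly in $\tau$. Choose $\ep_n\to0$ with $\sup_\tau d_\tau((e_n-\ep_n)_+)\to0$. For large $n$, strict comparison gives $r_n$ such that $r_n^*r_n=(e_n-2\ep_n)_+$ and $r_nr_n^*$ lies in the hereditary subalgebra of $(f_n-\frac12)_+$. Then $r=(r_n)$ satisfies $r=\min(2f,1)r$, which proves the first claim.

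Suppose an ideal $I$ contains $1-j$ with $j\in J$. Take $e$ as above with $ej=j$, and $b=b_0=1$. Then $I$ contains $1-e$, hence $r=(1-e)r$, hence $e$, hence $1$.
\end{proof}

\begin{NN}\label{haar}
Fix a self-adjoint $g\in\JS$ whose distribution under the trace is uniform on $[-1,1]$; see \cite{R}. Fix a unital embedding $\JS\subset A_\infty\cap A'$ and put $z=e^{i\pi g}$. Then $A$ and $\JS$ generate a copy of the simple algebra $A\otimes\JS$, and $\tau(az^k)=0$ for $a\in A$, $k\ne0$ and $\tau\in T(A_\infty)$. By \cite[Theorem 2.2]{DW}, there is also an isomorphism $\kappa:A\otimes\JS\to A$ such that $a\mapsto\kappa(a\otimes1)$ is strongly asymptotically unitarily equivalent to $\id_A$.
\end{NN}

\begin{NN}
For a unital $C^*$-algebra $B$, let $\Ka(B)$ be $U_\infty(B)$ modulo the closure of its commutator subgroup. The homomorphism $\Th:\Aff T(B)\to\Ka(B)$, $\hat h\mapsto[e^{2\pi ih}]$, maps onto the kernel of the quotient map $\pi_1:\Ka(B)\to K_1(B)$. If a path from $1$ to $w$ has de la Harpe--Skandalis determinant $f$, then $[w]=\Th f$. Write $\Kb(B)$ for the direct sum of $K_0(B)$ and all the groups $K_i(B;\Z/n)$. There are natural maps $\zeta^{(n)}:K_0(B;\Z/n)\to\Ka(B)$ such that $\pi_1\circ\zeta^{(n)}$ is the Bockstein map.

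The \emph{total invariant} of \cite{CGSTW} consists of $\Kb$, $K_1$, $\Ka$ and $\Aff T$. Its morphisms preserve the units and the order on $\Aff T$. They commute with the Bockstein operations, the pairing $K_0\to\Aff T$, and the maps $\Th$, $\pi_1$ and $\zeta^{(n)}$.
\end{NN}

\begin{thm}[{\cite[Theorems B and 1.1]{CGSTW}}]\label{class}
Let $C$ be a unital separable nuclear $C^*$-algebra satisfying the UCT.

{\rm(a)} A morphism from the total invariant of $C$ to that of $A$ which takes traces of $A$ to faithful traces is induced by a unital embedding. The embedding is unique up to approximate unitary equivalence.

{\rm(b)} Two full unital homomorphisms $C\to A_\infty$ with the same total invariant are unitarily equivalent.
\end{thm}

An \emph{$\af$-polynomial} is a $*$-polynomial with coefficients in $A$ in finitely many noncommuting symbols $\af^j(Y_i)$, $j\in\Z$. Every automorphism $\af$ of $A$ is cocycle conjugate to $\af\otimes\id_{\JS}$ (\cite{O}, \cite[Theorem A]{G1}), and hence has equivariant uniform property Gamma. So \cite[Theorem 4.2]{SW} gives the following.

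\begin{thm}\label{SW}
Let $h_1,\dots,h_l$ be $\af$-polynomials. Suppose that for all $\tau\in T(A)$ and $\ep>0$ there is a tuple $y$ of contractions in $A$ with $\max_m\|h_m(y)\|_{2,\tau}<\ep$. Then $h_1(y)=\dots=h_l(y)=0$ for some tuple $y$ of contractions in $A^\infty$.
\end{thm}

\begin{NN}
Let $R$ be the hyperfinite II$_1$ factor. The \emph{outer period} of $\theta\in\Aut(R)$ is the least $p\ge1$ such that $\theta^p$ is inner, or $\infty$ if there is none. If $\theta^p=\Ad W$, the \emph{obstruction} is the scalar $\gamma$ with $\theta(W)=\gamma W$. Let
$$\mathcal C=\{\infty\}\cup\{(p,\gamma):p\ge1,\ \gamma^p=1\}.$$
We use these results of Connes \cite{C1,C2,C3}.

(C1) Outer period and obstruction give a bijection from the outer conjugacy classes in $\Aut(R)$ onto $\mathcal C$. Every automorphism of $R$ is a pointwise $2$-norm limit of inner ones.

(C2) Suppose $q$ is the outer period of $\theta$, or the outer period is infinite and $q\ge1$ is arbitrary. Then $R^\omega\cap R'$ contains a partition of unity into $q$ projections which $\theta$ permutes cyclically.

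(C3) Two unital homomorphisms from a separable nuclear $C^*$-algebra to a II$_1$ factor which induce the same trace are approximately unitarily equivalent in $2$-norm. They are unitarily equivalent if the factor is a tracial ultraproduct.
\end{NN}

\section{Homotopy lemmas in the trace-kernel ideal}

Let $\xi\in C(\T)$ be the identity function. A unitary $u\in A_\infty\cap D'$ defines a homomorphism $\Phi_u:D\otimes C(\T)\to A_\infty$ by $\Phi_u(a\otimes f)=af(u)$.

\begin{lem}\label{prod}
An element of $\Ka(\ell^\infty(A))$ or of $\Kb(\ell^\infty(A))$ is zero if it is killed by every coordinate map.
\end{lem}

\begin{proof}
Let $w\in A$ be a unitary with $[w]=0$ in $\Ka(A)$. Consider the homomorphisms $C(\T)\to A_\infty$ sending $\xi$ to $z$ and to $wz$. By \ref{haar}, both induce Haar measure from every trace, and both are full. They agree on $[\xi]\in\Ka(C(\T))$, so they have the same total invariant. Theorem \ref{class}(b) gives $w=yzy^*z^*$ for a unitary $y\in A_\infty$. Thus $w$ is a norm limit of single commutators of unitaries of $A$. The same holds in $M_r(A)$. A unitary of $M_r(\ell^\infty(A))$ whose coordinates have class zero is therefore a limit of commutators. This settles $\Ka$. The claim for $K_0$ follows from cancellation of projections.

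Let $x\in K_1(\ell^\infty(A);\Z/n)$ have zero coordinates. Its Bockstein image in $K_0$ vanishes, so $x$ is the reduction of the class of a unitary $(w_k)$ with $[w_k]\in nK_1(A)$ for all $k$. As $\Aff T(A)$ is divisible and $A$ has stable rank one, there are unitaries $w_k'\in A$ with $[w_k]=n[w'_k]$ in $\Ka(A)$. By the first paragraph $[(w_k)]=n[(w_k')]$, so $x=0$.

Let $x\in K_0(\ell^\infty(A);\Z/n)$ have zero coordinates. Then $\zeta^{(n)}(x)=0$, so the Bockstein image of $x$ vanishes. Hence $x$ is the reduction of some $y\in K_0(\ell^\infty(A))$, whose coordinates have the form $ny_k'$. Choose an integer $L$ with $|\tau(y'_k)|<L$ for all $k$ and $\tau$. By strict comparison and cancellation, $y'_k+L[1]$ is the class of a projection in $M_{2L}(A)$. So the $y_k'$ are the coordinates of some $y'\in K_0(\ell^\infty(A))$. Then $y=ny'$ and $x=0$.
\end{proof}

For $c\in\Ka(A)$ put $|c|=\inf\{\|f\|:\Th f=c\}\in[0,\infty]$, and write $c_n\to c$ if $|c_n-c|\to0$. If a unitary $x\in A$ almost commutes with a projection $p\in M_r(A)$, let $d(x,p)\in\Ka(A)$ be the class of the unitary part of $p(x\otimes1_r)p+1-p$. Unitaries $w,w'\in M_r(A)$ with $\|w-w'\|<\ep<1$ satisfy $|[w]-[w']|\le r\ep$. In particular,
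$$d(y_nx_n,p)-d(y_n,p)-d(x_n,p)\to0$$
when $(x_n)$ and $(y_n)$ asymptotically commute with $p$.

\begin{lem}\label{HL}
Let $u=(u_n)\in1+J\cap D'$, where the $u_n$ are unitaries. Suppose that $\Phi_u$ and $\Phi_1$ agree on $\Kb$, and that $d(u_n,p)\to0$ for every projection $p$ in a matrix algebra over $D$. Then $u$ is connected to $1$ by a path of unitaries in $1+J\cap D'$.
\end{lem}

\begin{proof}
We compare $\Phi_{uz}$ with $\Phi_z$. They agree modulo $J$. So they agree on traces by (S3), and both are full by \ref{haar} and Lemma \ref{comp}. They are homotopic to $\Phi_u$ and $\Phi_1$ respectively, so they agree on $\Kb$.

The group $\Ka(D\otimes C(\T))$ is generated by the range of $\Th$, the image of $\Ka(D)$, and the classes $[p\otimes\xi+(1-p)\otimes1]$. The unitary $pu+1-p$ has a unitary lift whose coordinates have classes tending to $0$. Multiplying by exponentials which tend to $1$ makes these classes equal to $0$. By Lemma \ref{prod}, $[pu+1-p]=0$ in $\Ka(A_\infty)$. Hence $\Phi_{uz}$ and $\Phi_z$ agree on $\Ka$, and so on $K_1$.

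Theorem \ref{class}(b) gives a unitary $w\in A_\infty\cap D'$ with $wzw^*=uz$. Its image in $A^\infty$ commutes with $z$. By (S2), we may multiply $w$ on the right by a unitary commuting with $D$ and $z$ so that $w\in1+J$. The required path is $t\mapsto we^{it\pi g}w^*e^{-it\pi g}$, $t\in[0,1]$.
\end{proof}

\begin{lem}\label{det}
For every homomorphism $\lambda:K_0(A)\to\Aff T(A)$ there is an $A$-connected sequence $(y_k)$ such that $\|y_k-1\|_2\to0$ and $d(y_k,p)\to\Th\lambda[p]$ for every projection $p$ in a matrix algebra over $A$.
\end{lem}

\begin{proof}
Let $h_k=\pi g^{m_k}$, where $m_k$ is odd and so large that $\|h_k\|_2\le k^{-2}$. Then $h_k$ has trace zero and $e^{ih_k}$ has spectrum $\T$. Consider the embedding
$$A\otimes C(\T)\to A,\qquad a\otimes f\mapsto\kappa(a\otimes f(e^{ih_k})).$$
It agrees with $\id\otimes\mathrm{ev}_1$ on $\Kb$, and it kills $[p\otimes\xi+(1-p)\otimes1]$ in $\Ka$.

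Let $\mathrm{pr}:K_1(A\otimes C(\T))=K_1(A)\oplus K_0(A)\to K_0(A)$ be the projection. Add $\Th\circ\frac1k\lambda\circ\mathrm{pr}\circ\pi_1$ to the $\Ka$-component of the invariant of this embedding. The result is again a morphism of total invariants, because $\pi_1\circ\Th=0$ and $\lambda\circ\mathrm{pr}$ kills the torsion group $\mathrm{im}(\pi_1\circ\zeta^{(n)})$. By Theorem \ref{class}(a) it is induced by an embedding $\Psi_k$. The restriction of $\Psi_k$ to $A$ has the invariant of $\id_A$. After unitary conjugation we may therefore assume that $\Psi_k(a\otimes1)\to a$ for all $a\in A$.

Put $z_k=\Psi_k(1\otimes\xi)$, so that $\|z_k-1\|_2\le k^{-2}$. The projections $p_k=\Psi_k(p\otimes1)$ commute with $z_k$ and tend to $p$, and
\begin{equation}\label{pow}
[p_kz_k^j+1-p_k]=\Th\big(\tfrac jk\lambda[p]\big).
\end{equation}
Thus $d(z_k,p)\to0$. By Lemma \ref{prod}, the homomorphisms $(\Psi_k)_k$ and $(\id\otimes\mathrm{ev}_1)_k$ into $\ell^\infty(A)$ agree on $\Kb$. So Lemma \ref{HL} applies to $(z_k)$, and lifting the path shows that $(z_k)$ is $A$-connected. Let $z_k(t)$ be corresponding paths.

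Put $y_k=z_k^k$, and join $1$ to $y_k$ by the paths $z_k^jz_k(t)$, $0\le j<k$. Since $\|[z_k^j,a]\|\le2\|\Psi_k(a\otimes1)-a\|$ for every $j$, the sequence $(y_k)$ is $A$-connected. Finally $\|y_k-1\|_2\le1/k$, and (\ref{pow}) with $j=k$ gives the last assertion.
\end{proof}

\begin{thm}\label{corr}
Let $(x_n)$ be $D$-connected with $\|x_n-1\|_2\to0$, and let $H_n\subset A$ and $\eta_n>0$ be given. There are $(H_n,\eta_n)$-small unitaries $y_n$ such that $(y_nx_n)$ is connected to $1$ by a path of unitaries in $1+J\cap D'$.
\end{thm}

\begin{proof}
We may assume that the $H_n$ increase to a dense set and that $\eta_n\to0$. For large $n$, choose paths $x_n(t)$ from $1$ to $x_n$ with $\sup_t\|[x_n(t),a]\|\to0$ for $a\in D$. For a projection $p$ over $D$ and large $n$, let $f_n(p)\in\Aff T(A)$ be the determinant of the path of unitary parts of $px_n(t)p+1-p$. Then $d(x_n,p)=\Th f_n(p)$.

The function $f_n$ is additive on direct sums. Uniformly close paths have close determinants, so $f_n(p)-f_n(q)\to0$ if $p$ and $q$ are unitarily equivalent over $D$. We obtain a homomorphism from $K_0(D)$ to the vector space of all sequences in $\Aff T(A)$, bounded or not, modulo null sequences. Composing with a linear section of this quotient gives homomorphisms $\lambda_n:K_0(D)\to\Aff T(A)$ with $\lambda_n[p]-f_n(p)\to0$ for all $p$. If $D=\C1$, extend $\lambda_n$ to $K_0(A)$. This is possible because $[1_A]$ has infinite order and $\Aff T(A)$ is divisible.

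Let $p_1,p_2,\dots$ represent the unitary equivalence classes of projections over $D$. By Lemma \ref{det} for $-\lambda_n$, there is an $(H_n,\eta_n)$-small $y_n$ with
$$|d(y_n,p_j)+\Th\lambda_n[p_j]|<1/n\qquad(j\le n).$$
Put $u=(y_nx_n)$. This sequence is $D$-connected, $u\in1+J$, and $d(y_nx_n,p)\to0$ for all $p$.

Let $B=C([0,1],A)$. The paths from $1$ to $y_nx_n$ define a homomorphism $D\otimes C(\T)\to B_\infty$. Its compositions with the two endpoint maps $B_\infty\to A_\infty$ are $\Phi_1$ and $\Phi_u$. By Lemma \ref{prod}, the two endpoint maps $\ell^\infty(B)\to\ell^\infty(A)$ agree on $\Kb$. Moreover $\Kb(\ell^\infty(B))\to\Kb(B_\infty)$ is onto, since the total $K$-theory of $c_0(B)$ injects into that of $\ell^\infty(B)$. So $\Phi_1$ and $\Phi_u$ agree on $\Kb$, and Lemma \ref{HL} applies.
\end{proof}

\section{Stability without the Rokhlin property}

The first lemma is a form of equivariant property (SI). Its proof follows Matui--Sato \cite{MS} and Szab\'o \cite{Sz}; a version for a unique trace is in \cite[Section 2]{Naw}.

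\begin{lem}\label{wander}
Let $\af$ be aperiodic and let $e\in J\cap A'$ be a positive contraction. There is $s\in J\cap A'$ with $s^*s=e$, $es=0$ and $s^*\af^k(s)=0$ for all $k\ne0$.
\end{lem}

\begin{proof}
Fix $F\ni1$, $\ep>0$, $L\ge1$ and a pure state $\rho$ of $A$. By \cite[Lemma 3.1]{MS}, there are finitely many $a_i,b_i\in A$ with
$$\Big\|a-\sum_{i,j}\rho(a_i^*aa_j)b_i^*b_j\Big\|<\ep/2\qquad(a\in F).$$
For any $\eta>0$ there are positive elements $b,b_0\in A$ of norm one with $bb_0=b_0$ and
$$\|b\big(a_i^*aa_j-\rho(a_i^*aa_j)\big)b\|<\eta,\qquad\|ba_i^*\af^k(a_j)\af^k(b)\|<\eta$$
for $a\in F$, $0<|k|\le L$ and all $i,j$. Indeed, excision \cite{AAP} gives the first inequalities. By \cite[Lemma 1.1]{K0}, each of the others can be achieved inside any nonzero hereditary subalgebra. After each choice, perturb $b$ by functional calculus so that it acts as a unit on a nonzero hereditary subalgebra, and make the next choice there. This preserves the earlier inequalities.

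Take $r$ from Lemma \ref{comp} and put $s=\sum_ia_irb_i$. Then $es=0$. If $\eta$ is small, then $\|s^*as-ae\|<\ep$ for $a\in F$ and $\|s^*\af^k(s)\|<\ep$ for $0<|k|\le L$. The $\ep$-test now gives $s\in A_\infty$ with $es=0$, $s^*\af^k(s)=0$ for $k\ne0$, and $s^*as=ae$ for all $a\in A$. The last identity implies $[s,a]^*[s,a]=0$ and $s\in J$.
\end{proof}

The next proof combines averaging over orthogonal translates, as in \cite{GS,G2}, with the cyclic shift familiar from stable uniqueness theorems (cf.\ \cite{DE}).

\begin{lem}\label{stabJ}
Let $\af$ be aperiodic, and let $u$ be connected to $1$ by a path of unitaries in $1+J\cap D'$. For every $\ep>0$ there is a self-adjoint $h\in J\cap D'$ with $\|h\|\le\pi$ and $\|u-e^{ih}\af(e^{-ih})\|<\ep$.
\end{lem}

\begin{proof}
Choose unitaries $u=u_0,u_1,\dots,u_m=1$ in $1+J\cap D'$ with $\|u_j-u_{j+1}\|<\ep/2$. By (S1) there are $\af$-invariant positive contractions $f,e\in J\cap A'$ such that $f$ acts as a unit on each $u_j-1$ and $ef=f$. The $C^*$-algebra
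$$B=\{b\in J\cap D':eb=be=b\}$$
is $\af$-invariant and contains $f$ and each $u_j-1$. Take $s$ from Lemma \ref{wander}. For $N\ge1$ put
$$s_0=e^{1/2},\qquad s_j=N^{-1/2}\sum_{k=0}^{N-1}\af^{jN+k}(s)\,c_k(u_j)^*\quad(1\le j\le m).$$
Since $c_k(u_j)\in1+B$ commutes with $e$, we have $s_j^*s_l=\dt_{jl}e$. Since $\af(c_k(u_j))^*=c_{k+1}(u_j)^*u_j$, we have
\begin{equation}\label{eig}
\af(s_0)=s_0,\qquad\|\af(s_j)-s_ju_j\|\le2N^{-1/2}\quad(1\le j\le m).
\end{equation}
The formula $\Theta((b_{jl}))=\sum_{j,l}s_jb_{jl}s_l^*$ defines a homomorphism $M_{m+1}(B)\to J\cap D'$. Extend it unitally to the unitization.

Put $P=\mathrm{diag}(u_0,u_1,\dots,u_m)$ and $Q=\mathrm{diag}(1,u_1,\dots,u_m)$. Then $\Theta(PQ^*)=u$. A cyclic permutation matrix conjugates $Q$ to $\mathrm{diag}(u_1,\dots,u_m,1)$, which is within $\ep/2$ of $P$. Write that matrix as $e^{iM}$, with $M\in M_{m+1}(\C)$ self-adjoint and $\|M\|\le\pi$. The unitary $V=e^{iM\otimes f}$ is $\af$-invariant. As $f$ acts as a unit on the entries of $Q-1$, we have $VQV^*=e^{iM}Qe^{-iM}$, so $\|VQV^*-P\|<\ep/2$.

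Put $h=\Theta(M\otimes f)$ and $v=e^{ih}=\Theta(V)$. By (\ref{eig}),
$$\|\af(v)-\Theta(QVQ^*)\|\le8(m+1)^2N^{-1/2}.$$
For large $N$, therefore, $v\af(v)^*$ is within $\ep/2$ of $\Theta(VQV^*Q^*)$. The latter is within $\ep/2$ of $\Theta(PQ^*)=u$.
\end{proof}

\section{Central states and the tracial quotient}

In this section $\af$ need not be aperiodic. Let $X$ be the Polish space of extremal traces of $A$, on which $\af$ acts by $t\mapsto t\circ\af$. Let $X_0$ be the union of the infinite orbits. For $t\in X$ put $R_t=\pi_t(A)''\cong R$.

For a finite orbit $O$, the automorphism $\af$ extends to $R_O=\bigoplus_{t\in O}R_t$ and permutes the summands cyclically. Put $\|y\|_O=\max_{t\in O}\|y\|_{2,t}$. Let $p(O)$ be the least $p\ge1$ such that $\af^p$ is inner on $R_O$, or $\infty$ if there is none. The outer period of $\af^{|O|}$ on each $R_t$, $t\in O$, is then $p(O)/|O|$. Apply (C2) in one summand and take translates. This gives a partition of unity in $R_O^\omega\cap R_O'$ which $\af$ permutes cyclically. Its length is $p(O)$ if $p(O)<\infty$, and can be any multiple of $|O|$ otherwise.

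For $\tau\in T(A)$ put $\tilde\tau=\frac13\sum_{j\in\Z}2^{-|j|}\tau\circ\af^j$ and $\cN_\tau=\pi_{\tilde\tau}(A)''$. Both $\tau$ and $\af$ extend normally to $\cN_\tau$. Its central decomposition is $\int_X^\oplus R_t\,d\nu(t)$, where $\nu$ is the measure on $X$ representing $\tilde\tau$.

A \emph{section} is a bounded Borel map $y:X\to A$ with countable range. Sections form a $*$-algebra containing $A$, on which $\af$ acts by $\af(y)(t)=\af(y(t\circ\af))$. This algebra maps equivariantly to each $\cN_\tau$.

\begin{lem}\label{LG}
For $C,\ep>0$ there is $\ep'>0$ with the following property. Let $h_1,\dots,h_l$ be $\af$-polynomials of norm at most $C$ on tuples of unitaries of $A$. Suppose that

{\rm(i)} some tuple $y$ of unitary sections satisfies $\|h_m(y)(t)\|_{2,t}<\ep'$ for all $m$ and all $t\in X_0$;

{\rm(ii)} for each finite orbit $O$, some tuple $y$ of unitaries in $R_O$ satisfies $\|h_m(y)\|_O<\ep'$ for all $m$.

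\noindent Then some tuple $y$ of unitaries in $A$ satisfies $\|h_m(y)\|_2<\ep$ for all $m$.
\end{lem}

\begin{proof}
Take an integer $q$ with $(C+1)q^{-1/2}<\ep$, and put $\ep'=1/q$. By Kaplansky's theorem, the tuples in (ii) can be taken from a fixed dense sequence of tuples of unitaries of $A$. On each finite orbit choose the first one that works. This choice is Borel and constant on orbits. So we may assume that (i) holds for all $t\in X$.

Fix $\tau$ and work in the type II$_1$ algebra $\cN_\tau$. The spectral projection of $|h_m(y)|$ for $(q^{-1/2},\infty)$ has centre-valued trace at most $1/q$. It therefore lies under $e^{(m)}_{11}$ for a unital system of $q\times q$ matrix units $(e_{ij}^{(m)})$. Hence
$$h_m(y)(1-e^{(m)}_{11})=q^{-1/2}z_m$$
for a contraction $z_m$. These equations, the matrix unit relations, and the unitarity of the entries of $y$ form a finite system of $\af$-polynomial equations in contractions. The system does not depend on $\tau$. By Kaplansky's theorem it satisfies the hypothesis of Theorem \ref{SW}, so it has a solution in $A^\infty$.

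Lift the unitaries of this solution to tuples $y_n$ of unitaries of $A$, using (S2). Every trace takes the value $1/q$ on $e_{11}^{(m)}$. Thus $\limsup_n\|h_m(y_n)\|_2\le(C+1)q^{-1/2}$.
\end{proof}

If $X$ is finite, the lemma is immediate from Kaplansky's theorem. The next lemma parallels the known description of traces on crossed products; see \cite{U}.

Suppose that $p=p(O)<\infty$ and $\af^p=\Ad W$ on $R_O$. For $t\in O$ define
$$\phi_{t,W}(aU^{pj})=t(aW^j),\qquad\phi_{t,W}(aU^k)=0\quad(p\nmid k).$$
This is the conditional expectation onto $A\rtimes p\Z$ followed by a trace, so $\phi_{t,W}\in S(\af)$. The dual action of $\zeta\in\T$ and the generator of $\Z$ act by
\begin{equation}\label{act}
\phi_{t,W}\mapsto\phi_{t,\zeta^pW}\qquad\text{and}\qquad\phi_{t,W}\mapsto\phi_{t\circ\af,\,\af^{-1}(W)}.
\end{equation}

\begin{lem}\label{fibre}
If $\af$ is strongly outer, the restriction map $S(\af)\to T(A)$ is bijective. In general, its fibre over $t\in X$ is a point unless $t$ lies in a finite orbit $O$ with $p(O)<\infty$. In that case $\mu\mapsto\int\phi_{t,\zeta W}\,d\mu(\zeta)$ is an affine homeomorphism from the probability measures on $\T$ onto the fibre.
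\end{lem}

\begin{proof}
Each fibre contains the state obtained from the conditional expectation onto $A$. Suppose that $\phi\in S(\af)$ and that $a\mapsto\phi(aU^k)$ is nonzero for some $k\ne0$. Put $\tau=\phi|_A$. By (\ref{semi}), $\phi(aU^k)=\tilde\tau(a\eta)$ for some $\eta\in L^2(\cN_\tau)$ supported under the support of $\tau$. Centrality gives $\eta b=\af^k(b)\eta$ for $b\in\cN_\tau$. So $|\eta|$ and $|\eta^*|$ are central. The polar part of $\eta$ is then a unitary in a central summand of $\cN_\tau$. This summand is $\af^k$-invariant, and the polar part implements $\af^k$ on it. In particular $\af$ is not strongly outer. If $\tau=t\in X$, the summand is $R_t$, so the orbit $O$ of $t$ is finite and $p=p(O)$ divides $k$.

In the last case, extend $a\mapsto\phi(aU^{pj})$ to a normal functional $f_j$ on $R_t$. Then $b\mapsto f_j(bW^{-j})$ is tracial, so $\phi(aU^{pj})=\gamma_jt(aW^j)$ for scalars $\gamma_j$. Let contractions $a_j\in A$ approximate $W^{-j}$ in $2$-norm. Then
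$$\phi\big(a_jU^{pj}(a_lU^{pl})^*\big)=\gamma_{j-l}\,t(a_l^*a_jW^{j-l})$$
approximates $\gamma_{j-l}$. So $(\gamma_j)$ is positive definite with $\gamma_0=1$, and is the moment sequence of a unique probability measure on $\T$.
\end{proof}

\begin{prop}\label{Tex}
Suppose that $\af$ and $\bt$ agree on $T(A)$ and that $\Lambda:S(\af)\to S(\bt)$ is an isomorphism. There are unitaries $x_n\in A$ such that, for all $a\in A$ and $k\ge1$, $\|x_n\af(a)x_n^*-\bt(a)\|_2\to0$ and
\begin{equation}\label{conv}
\sup_{\phi\in S(\af)}\big|\phi(ac_k(x_n)U_\af^k)-(\Lambda\phi)(aU_\bt^k)\big|\to0 .
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: a polynomial formulation.} The $A$-central functionals on $A\rtimes_\af\Z$ form a weak* closed space which is closed under adjoints and Jordan decomposition. The hermitian part of its unit ball is thus the convex hull of $S(\af)\cup-S(\af)$. By the Krein--\v Smulian theorem, each continuous affine function on $S(\af)$ is evaluation at an element of $A\rtimes_\af\Z$. The function $\phi\mapsto(\Lambda\phi)(aU_\bt^k)$ is homogeneous of degree $k$ for the dual action. Taking a Fourier coefficient, we find $b=b(a,k)\in A$ with
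\begin{equation}\label{b}
(\Lambda\phi)(aU_\bt^k)=\phi(bU_\af^k)\qquad(\phi\in S(\af)).
\end{equation}

Fix $\ep>0$ and finitely many pairs $(a,k)$. Let $C$ bound all the numbers $2\|a\|+\|b\|$. Take $\ep'$ from Lemma \ref{LG}, and choose $r$ with $(3/4)^{r/2}C<\ep'/2$. Consider the $\af$-polynomials
\begin{equation}\label{polys}
x\af(a)-\bt(a)x,\qquad P^k_{w_r}\cdots P^k_{w_1}\big(ac_k(x)-b\big),
\end{equation}
with separate variables $w_i$ for each pair. By (\ref{semi}) and (\ref{b}), it suffices to make them smaller than $\ep$ in $\|\cdot\|_2$. We check the hypotheses of Lemma \ref{LG}.

\emph{Step 2: infinite orbits.} For $t\in X_0$, apply (C3) to $\pi_t\circ\af$ and $\pi_t\circ\bt$. Let $x(t)$ be the first member of a dense sequence of unitaries of $A$ which makes the first polynomials in (\ref{polys}) smaller than $\ep'$ in $\|\cdot\|_{2,t}$.

The graph joining $t$ to $t\circ\af^k$, whenever these differ, has degree at most two. So it has a Borel colouring $w$ by the three cube roots of unity \cite[Proposition 4.6]{KST}. At each $t\ne t\circ\af^k$, the map $P^k_w$ is multiplication by a scalar of modulus $1/2$. Taking all $w_i=w$ proves (i).

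\emph{Step 3: the choice of $x$ on a finite orbit $O$.} The extensions of $\af$ and $\bt$ agree on the centre of $R_O$. By Lemma \ref{fibre} and (\ref{act}), they have the same value $p=p(O)$. If $p=\infty$, use (C1) to choose a unitary $x\in R_O$ with $\Ad x\circ\af$ close to $\bt$.

Suppose that $p<\infty$ and $\af^p=\Ad W$. The map $\Lambda$ preserves the fibres and their extreme points. So there is a unitary $W'\in R_O$ implementing $\bt^p$ such that $\Lambda\phi_{t,W}=\phi_{t,W'}$ for all $t\in O$. Write $\af^{-1}(W)=\gamma W$ with $\gamma$ central. By (\ref{act}) and the equivariance of $\Lambda$, we have $\bt^{-1}(W')=\gamma W'$.

Let $n=|O|$ and let $e$ be a minimal central projection of $R_O$. It follows that $\af^n$ and $\bt^n$ have the same outer period and obstruction on $R_Oe$. By (C1), $\theta_0\bt^n\theta_0^{-1}=\Ad v_0\circ\af^n$ there, for some automorphism $\theta_0$ and unitary $v_0$. Put $\theta=\af^j\theta_0\bt^{-j}$ on $R_O\af^j(e)$ for $0\le j<n$, and put $v=v_0+1-e$. Then $\theta$ fixes the centre and $\theta\bt\theta^{-1}=\Ad v\circ\af$.

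Both $\theta(W')$ and $c_p(v)W$ implement $(\Ad v\circ\af)^p$, and $(\Ad v\circ\af)^{-1}$ multiplies both by $\gamma$. Their quotient is thus central and $\af$-invariant, hence scalar. After multiplying $v$ by a scalar, we have $\theta(W')=c_p(v)W$. Choose unitaries $y_i$ with $\Ad y_i\to\theta$, and put $x_i=y_i^*v\af(y_i)$. Then $\Ad x_i\circ\af\to\bt$ and
$$c_p(x_i)W=y_i^*c_p(v)Wy_i\to W'.$$
For $k=pj$ and $t\in O$, equation (\ref{b}) now gives
\begin{equation}\label{comp0}
t\big((ac_k(x_i)-b)W^j\big)=t\big(a(c_p(x_i)W)^j\big)-t(aW'^j)\to0.
\end{equation}
Take $x=x_i$ with $i$ large.

\emph{Step 4: the choice of the $w_i$ on $O$.} If $|O|\nmid k$, use the colouring of Step 2. Otherwise work separately in each $R_t$. Its unitary group acts on $L^2(R_t)$ by $\eta\mapsto w\eta\af^k(w)^*$. The space of fixed vectors is $\C W^{-j}$ if $k=pj$, and is zero otherwise. By (\ref{comp0}), we may assume that the component of $ac_k(x)-b$ in this space has norm less than $\ep'/2$.

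If $\eta$ is orthogonal to the fixed vectors, then $0$ lies in the closed convex hull of its orbit. So some unitary $w$ satisfies $\mathrm{Re}\langle w\eta\af^k(w)^*,\eta\rangle\le\frac12\|\eta\|^2$. Then $\|P_w^k\eta\|^2\le\frac34\|\eta\|^2$, and $P_w^k\eta$ is again orthogonal to the fixed vectors. Repeating this $r$ times proves (ii).
\end{proof}

\begin{prop}\label{Tun}
Let $x=(x_n)$ be a sequence of unitaries of $A$. Assume one of the following.

{\rm(a)} $D=A$, and $\|[x_n,a]\|_2\to0$ and $|a(c_k(x_n)-1)|_k\to0$ for all $a\in A$ and $k\ge1$.

{\rm(b)} $D=\C1$ and $\af$ is strongly outer.

\noindent Then $x=v\af(v)^*$ in $A^\infty$ for some unitary $v\in A^\infty\cap D'$.
\end{prop}

\begin{proof}
Fix a set of contractions $F\subset D$ and $\ep>0$. By the $\ep$-test, it suffices to show that for all large $n$ the polynomials
\begin{equation}\label{polys2}
x_n\af(v)-v,\qquad[v,a]\quad(a\in F)
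\end{equation}
satisfy the hypotheses of Lemma \ref{LG}, with $C=2$. Choose $N$ with $\pi/N<\ep'/2$.

We begin with the usual tower argument. For $L\in\{N,N+1\}$, (S2) gives self-adjoint $k_{L,n}\in A$ of norm at most $\pi$ which asymptotically commute with $D$ and satisfy $\|c_L(x_n)-e^{ik_{L,n}}\|_2\to0$. Suppressing $n$, put
$$v_{L,j}=c_j(x_n)\,\af^{j-L}\big(e^{-ijk_{L,n}/L}\big)\qquad(0\le j\le L).$$
Then $v_{L,0}=1$ and $\|x_n\af(v_{L,j})-v_{L,j+1}\|\le\pi/N$. As $n\to\infty$, we have $\|v_{L,L}-1\|_2\to0$ and $\|[v_{L,j},a]\|_2\to0$ for $a\in D$.

Suppose that projections $e_{L,j}$, $0\le j<L$, commute with $A$, have total sum $1$, and satisfy $\af(e_{L,j})=e_{L,j+1}$ for $j<L-1$. Put $v=\sum v_{L,j}e_{L,j}$. Since $\sum_L\af(e_{L,L-1})=\sum_Le_{L,0}$,
$$\Big\|x_n\af(v)-v-\sum_L(v_{L,L}-1)\af(e_{L,L-1})\Big\|\le\pi/N.$$
So $v$ makes (\ref{polys2}) smaller than $\ep'$ in $2$-norm once $n$ exceeds a bound which does not depend on the projections.

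Over $X_0$ such projections are supplied by a Borel partition into two towers of heights $N$ and $N+1$ \cite[Proposition 7.1]{GW}. If $p(O)\ge N^2$, they exist in $R_O^\omega\cap R_O'$: cut a cyclic tower of length at least $N^2$ into pieces of lengths $N$ and $N+1$. A solution in $R_O^\omega$ gives one in $R_O$. This finishes case (b), where $p(O)=\infty$ for all $O$.

In case (a), the orbits with $p=p(O)<N^2$ remain. We claim that, given $G$ and $\eta>0$, for all large $n$ and each such orbit there is a unitary $v_0\in R_O$ with
\begin{equation}\label{v0}
\|c_p(x_n)\af^p(v_0)-v_0\|_O<\eta,\qquad\|[v_0,a]\|_O<\eta\quad(a\in G).
\end{equation}
Otherwise, along a subsequence, this fails on orbits $O_n$ with a common size and a common $p$. Write $\af^p=\Ad W_n$ on $R_{O_n}$. The tracial ultraproduct of the $R_{O_n}$ is a finite sum of ultraproducts of II$_1$ factors. In it, $W=(W_n)$ and $W'=(c_p(x_n)W_n)$ both implement $\af^p$ on $A$. For $t_n\in O_n$ and $j\ge1$,
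$$t_n\big(a(c_p(x_n)W_n)^j\big)-t_n(aW_n^j)=\phi_{t_n,W_n}\big(a(c_{pj}(x_n)-1)U^{pj}\big)\to0.$$
So the two resulting representations of the nuclear algebra $A\rtimes_{\af^p}\Z$ induce the same trace in each summand. By (C3), there is a unitary $v_0$ which commutes with $A$ and satisfies $v_0Wv_0^*=W'$. Equivalently, $W'v_0W^*=v_0$. A unitary lift of $v_0$ contradicts the choice of the $O_n$, and the claim follows.

Let $e_0,\dots,e_{p-1}$ be a cyclic tower in $R_O^\omega\cap R_O'$, and put $v=\sum_{j<p}c_j(x_n)\af^j(v_0)e_j$. Then
$$x_n\af(v)-v=\big(c_p(x_n)\af^p(v_0)-v_0\big)e_0.$$
Take $G=\bigcup_{0\le j<N^2}\af^{-j}(F)$ and $\eta=\ep'/2N^2$ in (\ref{v0}). For large $n$, this makes (\ref{polys2}) smaller than $\ep'$ on all the remaining orbits.
\end{proof}

\section{The conjugacy theorem}

\begin{lem}\label{stab}
Let $\af$ be aperiodic. For all $F$ and $\ep>0$ there are $G$ and $\dt>0$ with the following property. Suppose that $x$ is $(G,\dt)$-connected and that $|a(c_k(x)-1)|_k<\dt$ for $a\in G$ and $1\le k\le1/\dt$. Then for all $H$ and $\eta>0$ there are an $(H,\eta)$-small $y$ and an $(F,\ep)$-connected $v$ with
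$$\|yx-v\af(v)^*\|<\ep.$$
If $\af$ is strongly outer and $F=\emptyset$, this conclusion holds for every $x$ in the identity component $U_0(A)$.
\end{lem}

\begin{proof}
Suppose the first statement fails. Take $G_n$ increasing to a dense set and $\dt_n=1/n$. We obtain unitaries $x_n$ which satisfy the hypothesis for $(G_n,\dt_n)$, and pairs $(H_n,\eta_n)$ for which the conclusion fails. Put $D=A$. If the second statement fails, take constant sequences and $D=\C1$.

In either case $(x_n)$ is $D$-connected and Proposition \ref{Tun} applies. By (S2), there is a $D$-connected sequence $(v_n)$ such that $x_n'=v_n^*x_n\af(v_n)$ satisfies $\|x'_n-1\|_2\to0$. The sequence $(x_n')$ is also $D$-connected. Theorem \ref{corr} and Lemma \ref{stabJ} give $(v_n^*H_nv_n,\eta_n)$-small unitaries $y_n'$ and a $D$-connected sequence $(v_n')$ with
$$\limsup_n\|y_n'x_n'-v_n'\af(v_n')^*\|<\ep.$$
The unitary $y_n=v_ny_n'v_n^*$ is $(H_n,\eta_n)$-small, and $y_nx_n=v_ny_n'x_n'\af(v_n)^*$. So $y_n$ and $v_nv_n'$ satisfy the conclusion for large $n$, a contradiction.
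\end{proof}

A \emph{bridge} from $\af$ to $\bt$ is a pair $(\Lambda,u)$, where $\Lambda:S(\af)\to S(\bt)$ is an isomorphism and $(u(t))_{t\ge0}$ is a continuous path of unitaries with $u(0)=1$ and $\Ad u(t)\circ\af\to\bt$. Write $\af\sim_{G,\dt}\bt$ if there is a bridge such that
$$\|[u(t),a]\|<\dt\qquad\text{and}\qquad|(\Lambda\phi)(aU_\bt^k)-\phi(aU_\af^k)|<\dt$$
for all $t\ge0$, $a\in G$, $\phi\in S(\af)$ and $1\le k\le1/\dt$. The relation is symmetric, as one sees from $(\Lambda^{-1},u^*)$. It implies that $\|\af(a)-\bt(a)\|\le\dt$ whenever $\af(a)\in G$.

\begin{lem}\label{short}
{\rm(a)} Let $(\Lambda,u)$ be a bridge from $\af$ to $\bt$. There is a bounded norm-central sequence of self-adjoint elements $h_n$ such that $x_n=e^{ih_n}u(n)$ satisfies {\rm(\ref{conv})}. For each $(G,\dt)$, we have $\Ad x_n\circ\af\sim_{G,\dt}\bt$ for large $n$.

{\rm(b)} For each $(G,\dt)$ there is $\eta>0$ such that, if $\af\sim_{G,\dt/2}\bt$ and $y$ is $(G,\eta)$-small, then $\Ad y\circ\af\sim_{G,\dt}\bt$.
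\end{lem}

\begin{proof}
(a) The automorphisms agree on $T(A)$, so Proposition \ref{Tex} gives unitaries $x_n'$. The unitary $(x_n'u(n)^*)$ of $A^\infty$ commutes with $A$. By (S2) we can choose $(h_n)$ with $\|x_n-x_n'\|_2\to0$, and then (\ref{conv}) follows from (\ref{semi}). As a bridge from $\Ad x_n\circ\af$ to $\bt$, use $\Lambda$ and the path $e^{-ish_n}$, $0\le s\le1$, followed by $u(t)u(n)^*e^{-ih_n}$, $t\ge n$. The required estimates follow from (\ref{conv}) and the fact that $\sup_{t\ge n}\|[u(t)u(n)^*,a]\|\to0$ for each $a$.

(b) Let $(\Lambda,u)$ be the given bridge and let $y(s)$ be the given path from $1$ to $y$. Use $\Lambda$ and the path $y(s)^*$ followed by $u(t)y^*$. The estimates follow from (\ref{semi}) and $\|c_k(y)-1\|_2\le k\eta$.
\end{proof}

\begin{lem}\label{step}
Let $\af$ be aperiodic. For each $(F,\ep)$ there is $(G,\dt)$ with the following property. If $\af\sim_{G,\dt}\bt$, then for every $(G',\dt')$ there are an $(F,\ep)$-connected $v$ and a unitary $w$ with $\|w-1\|<\ep$ such that
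$$\Ad(wv)\circ\af\circ\Ad v^*\sim_{G',\dt'}\bt.$$
\end{lem}

\begin{proof}
Let $(G,2\dt)$ be the pair given by Lemma \ref{stab}. Apply Lemma \ref{short}(a) to a bridge witnessing $\af\sim_{G,\dt}\bt$. For large $n$, the unitary $x=x_n$ is $(G,2\dt)$-connected, and by (\ref{conv}) it satisfies the other hypothesis of Lemma \ref{stab}. Also $\Ad x\circ\af\sim_{G',\dt'/2}\bt$ for large $n$. By Lemmas \ref{stab} and \ref{short}(b), we can choose $y$ and an $(F,\ep)$-connected $v$ such that $\Ad(yx)\circ\af\sim_{G',\dt'}\bt$ and $yx=wv\af(v)^*$ with $\|w-1\|<\ep$. Finally, $\Ad(yx)\circ\af=\Ad(wv)\circ\af\circ\Ad v^*$.
\end{proof}

\begin{thm}\label{MT}
Let $A$ be a unital separable simple nuclear $\JS$-stable $C^*$-algebra which satisfies the UCT and has a trace. Let $\af,\bt\in\Aut(A)$ be aperiodic.

{\rm(1)} The automorphisms $\af$ and $\bt$ are strongly outer conjugate if and only if they are asymptotically unitarily equivalent and $S(\af)\cong S(\bt)$.

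{\rm(2)} Suppose that both are strongly outer. Then the condition $S(\af)\cong S(\bt)$ may be omitted in {\rm(1)}. Moreover, they are strongly asymptotically unitarily equivalent if and only if there are unitaries $u_n$ and strongly asymptotically inner automorphisms $\sigma_n$ with
$$\af=\Ad u_n\circ\sigma_n\circ\bt\circ\sigma_n^{-1}\qquad\text{and}\qquad\|u_n-1\|\to0.$$
\end{thm}

\begin{proof}
(1) Suppose that (\ref{oc}) holds with $\sigma$ strongly asymptotically inner. Then $\af\bt^{-1}=\Ad u\circ\sigma\circ(\bt\sigma^{-1}\bt^{-1})$ is asymptotically inner, and strongly so if $u\in U_0(A)$. Since $\sigma$ fixes every trace, its extension to the crossed products gives $S(\bt)\cong S(\sigma\bt\sigma^{-1})=S(\af)$.

For the converse, an inner perturbation of $\af$ lets us assume that there is a bridge from $\af$ to $\bt$. Fix $\ep>0$ and a dense sequence $a_0,a_1,\dots$ in $A$, and put $\ep_k=2^{-k}\ep$. We construct automorphisms $\theta_k$ and unitaries $x,v_k,w_k,V_k,W_k$. They start from
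$$\theta_0=\bt,\qquad\theta_1=\Ad x\circ\af,\qquad V_0=V_1=W_0=W_1=1,$$
and satisfy
\begin{equation}\label{rec}
\theta_{k+2}=\Ad(w_kv_k)\circ\theta_k\circ\Ad v_k^*,\quad V_{k+2}=v_kV_k,\quad W_{k+2}=w_kv_kW_kv_k^*.
\end{equation}
Thus $\theta_k=\Ad(W_kV_k)\circ\theta_i\circ\Ad V_k^*$, where $i\in\{0,1\}$ has the parity of $k$. In particular each $\theta_k$ is aperiodic.

Once $\theta_k,V_k,W_k$ are known, put
$$F_k=\{W_k\}\cup\{a_j,\ V_ka_jV_k^*:j\le k\}.$$
Let $(G_k,\dt_k)$ be given by Lemma \ref{step} for $\theta_k$ and $(F_k,\ep_k)$. We may assume that $\dt_k\le\ep_k$ and that $\theta_k(a_j)\in G_k$ for $j\le k$.

The pair $(G_0,\dt_0)$ does not depend on $x$. So Lemma \ref{short}(a) lets us choose $x\in U_0(A)$ with $\theta_0\sim_{G_0,\dt_0}\theta_1$. Suppose that $\theta_k\sim_{G_k,\dt_k}\theta_{k+1}$. The pair $(G_{k+1},\dt_{k+1})$ is already defined. Lemma \ref{step} gives an $(F_k,\ep_k)$-connected $v_k$ and a unitary $w_k$ with $\|w_k-1\|<\ep_k$ such that $\theta_{k+2}\sim_{G_{k+1},\dt_{k+1}}\theta_{k+1}$. By symmetry the induction continues.

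For $j\le k$, the choice of $F_k$ gives
$$\|\Ad V_{k+2}(a_j)-\Ad V_k(a_j)\|<\ep_k,\qquad\|\Ad V^*_{k+2}(a_j)-\Ad V_k^*(a_j)\|<\ep_k.$$
So $\Ad V_{2k+i}$ converges pointwise to an automorphism $\rho_i$, for $i=0,1$. The first estimate also holds along the path from $V_k$ to $v_kV_k$. Concatenating these paths shows that $\rho_i$ is strongly asymptotically inner.

Similarly, $\|W_{k+2}-W_k\|<2\ep_k$ and $\|W_{k+2}-1\|<\ep_k+\|W_k-1\|$. So $W_{2k+i}$ converges to a unitary $W^{(i)}$, and $\|W^{(0)}-1\|+\|W^{(1)}-1\|\le2\ep$. Since $\|\theta_k(a_j)-\theta_{k+1}(a_j)\|\le\ep_k$ for $j\le k$, the even and odd limits of $(\theta_k)$ agree:
$$\Ad W^{(0)}\circ\rho_0\bt\rho_0^{-1}=\Ad W^{(1)}\circ\rho_1\theta_1\rho_1^{-1}.$$
With $\sigma=\rho_1^{-1}\rho_0$ and $u=\rho_1^{-1}(W^{(1)*}W^{(0)})$, we obtain
\begin{equation}\label{end}
\Ad x\circ\af=\Ad u\circ\sigma\circ\bt\circ\sigma^{-1},\qquad\|u-1\|\le2\ep.
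\end{equation}
This proves (1).

(2) By Lemma \ref{fibre}, $S(\af)$ and $S(\bt)$ are both identified with $T(A)$, with trivial dual action. The actions of $\Z$ agree when $\af$ and $\bt$ are asymptotically unitarily equivalent. This proves the first assertion. The ``if'' part of the second follows from the first paragraph of the proof.

Suppose that $\af$ and $\bt$ are strongly asymptotically unitarily equivalent. Then a bridge exists without perturbing $\af$. At the start of the construction, choose $x_0\in U_0(A)$ with $\Ad x_0\circ\af\sim_{G_0,\dt_0/2}\bt$. By the last part of Lemma \ref{stab} and by Lemma \ref{short}(b), we may take $x=yx_0=wv\af(v)^*$, where $v\in U_0(A)$ and $\|w-1\|<\ep$. With $\sigma'=\Ad v^*\circ\sigma$, equation (\ref{end}) becomes
$$\af=\Ad(v^*w^*uv)\circ\sigma'\circ\bt\circ\sigma'^{-1}.$$
Here $\sigma'$ is strongly asymptotically inner and $\|v^*w^*uv-1\|<3\ep$.
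\end{proof}

\section{Existence of aperiodic automorphisms with prescribed invariants}

In this section $A$ has a unique trace $\tau$, and $R=\pi_\tau(A)''$. Let $\chi(\af)\in\mathcal C$ be Connes' invariant of the extension of $\af$ to $R$. The proof of the next lemma is a back-and-forth argument of the kind used in \cite{FKK}.

\begin{lem}\label{lift}
Every $\theta\in\Aut(R)$ agrees, modulo inner automorphisms of $R$, with the extension of a strongly asymptotically inner automorphism of $A$.
\end{lem}

\begin{proof}
By (S2) and Kaplansky's theorem, for each $(F,\ep)$ there is $(G,\dt)$ with the following property: every unitary $c\in R$ with $\|[c,a]\|_2<\dt$ for $a\in G$ has the form $wv$, where $v\in A$ is $(F,\ep)$-connected and $\|w-1\|_2<\ep$. Call $\rho\in\Aut(R)$ \emph{$(G,\dt)$-trivial} if $\|\rho(a)-a\|_2<\dt$ for $a\in G$.

We follow the proof of Theorem \ref{MT}, with $\theta_0=\id_R$, $\theta_1=\Ad c\circ\theta$ and $\theta_{k+2}=\Ad(w_kv_k)\circ\theta_k$. Define $V_k\in A$ and $W_k\in R$ by (\ref{rec}), so that $\theta_k=\Ad(W_kV_k)\circ\theta_i$. In $F_k$, replace $W_k$ by an element of $A$ within $\ep_k$ of it in $2$-norm. Let $(G_k,\dt_k)$ correspond to $(F_k,\ep_k)$ as above, with $a_0,\dots,a_k\in G_k$ and $\dt_k\le\ep_k$.

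We arrange that $\theta_{k+1}\theta_k^{-1}$ is $(G_k,\dt_k)$-trivial for every $k$. For $k=0$, choose $c$ by (C1). Given this for $k$, approximate $\theta_{k+1}\theta_k^{-1}$ by $\Ad c_k$ so closely that $\Ad c_k$ is $(G_k,\dt_k)$-trivial and $\Ad c_k\circ\theta_k\theta_{k+1}^{-1}$ is $(G_{k+1},\dt_{k+1})$-trivial. Then factor $c_k=w_kv_k$.

As before, $\Ad V_{2k+i}$ converges to a strongly asymptotically inner $\rho_i\in\Aut(A)$. The sequence $W_{2k+i}$ converges in $2$-norm to a unitary $W^{(i)}\in R$. Since $\theta_{k+1}\theta_k^{-1}\to\id_R$, we get $\Ad W^{(0)}\circ\rho_0=\Ad W^{(1)}\circ\rho_1\circ\theta_1$ on $R$. So $\rho_1^{-1}\rho_0$ is as required.
\end{proof}

\begin{thm}\label{Ex}
Suppose that $A$ has a unique trace. For each $\psi\in\Aut(A)$ and $\chi\in\mathcal C$, there is an aperiodic automorphism $\af$ which is strongly asymptotically unitarily equivalent to $\psi$ and has $\chi(\af)=\chi$.
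\end{thm}

\begin{proof}
By (C1) and Lemma \ref{lift}, there is $\af_0$ with these properties, except perhaps aperiodicity. Let $h_k\in\JS$ be as in the proof of Lemma \ref{det}. Put $\sigma=\bigotimes_k\Ad e^{ih_k}$ on $\JS\cong\bigotimes_k\JS$, and put $\af=\kappa\circ(\af_0\otimes\sigma)\circ\kappa^{-1}$.

Since $\sum\|h_k\|_2<\infty$, the automorphism $\sigma$ is inner on the weak closure of $\JS$. Hence $\chi(\af)=\chi(\af_0)$. For $m\ne0$, the unitary $e^{imh_k}$ has full spectrum in a simple algebra, so $\|\Ad e^{imh_k}-\id\|=2$. Thus $(\af_0\otimes\sigma)^m$ acts nontrivially on some central sequence in $1\otimes\JS$, and is not inner. Finally, $j=\kappa(\,\cdot\otimes1)$ satisfies $\af\circ j=j\circ\af_0$. By \ref{haar}, $\af$ and $\af_0$ are strongly asymptotically unitarily equivalent.
\end{proof}

\section{Classification of aperiodic automorphisms}

Let $\mathrm{AInn}(A)$ be the group of asymptotically inner automorphisms.

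\begin{thm}\label{mono}
Let $A$ be as in Theorem \ref{MT}, with a unique trace. The map $\af\mapsto([\af],\chi(\af))$ induces a bijection from the strong outer conjugacy classes of aperiodic automorphisms of $A$ onto
$$\big(\Aut(A)/\mathrm{AInn}(A)\big)\times\mathcal C.$$
\end{thm}

\begin{proof}
By Lemma \ref{fibre}, $S(\af)$ is a point if $\chi(\af)=\infty$. If $\chi(\af)=(p,\gamma)$, it is the set of probability measures on $\T$. By (\ref{act}), $\zeta\in\T$ then acts by rotation through $\zeta^p$, and the generator of $\Z$ acts by rotation through $\bar\gamma$. So $S(\af)\cong S(\bt)$ exactly when $\chi(\af)=\chi(\bt)$. Now apply Theorems \ref{MT} and \ref{Ex}.
\end{proof}

\begin{cor}
Let $A$ be $\JS$ or an infinite-dimensional UHF algebra. Then $\chi$ is a bijection from the outer conjugacy classes of aperiodic automorphisms of $A$ onto $\mathcal C$.
\end{cor}

\begin{proof}
The invariant $\chi$ is preserved by outer conjugacy, so it suffices to know that every automorphism of $A$ is asymptotically inner. For $\JS$ this is \cite[Theorem 2.2]{DW}. An automorphism of a UHF algebra agrees with some $\Ad u_n$ on the $n$-th matrix subalgebra. The unitary $u_n^*u_{n+1}$ lies in the relative commutant of that subalgebra, whose unitary group is connected. So the $u_n$ can be joined into the required path.
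\end{proof}

The case $\chi=\infty$ is due to Kishimoto \cite{K1} for UHF algebras and to Sato \cite{Sa} for $\JS$.

For the algebras considered in \cite{L2}, asymptotic unitary equivalence is described by $K$-theory. Let $\mathfrak K(\af)$ consist of the $KK$-class of $\af$ and its actions on $T(A)$ and on $\Ka(A)$. Let $\overline R_{\af,\bt}$ be the rotation class defined in \cite[Section 7]{L2}. By \cite[Theorem 7.2]{L1}, $\af$ and $\bt$ are asymptotically unitarily equivalent exactly when $\mathfrak K(\af)=\mathfrak K(\bt)$ and $\overline R_{\af,\bt}=0$. These algebras are $\JS$-stable when infinite-dimensional, so Theorem \ref{MT} gives the following.

\begin{cor}
Let $A$ be a unital separable simple nuclear $C^*$-algebra of tracial rank at most one which satisfies the UCT. Aperiodic automorphisms $\af,\bt$ of $A$ are strongly outer conjugate if and only if
$$\mathfrak K(\af)=\mathfrak K(\bt),\qquad\overline R_{\af,\bt}=0\qquad\text{and}\qquad S(\af)\cong S(\bt).$$
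\end{cor}

\begin{rem}
The conclusion $\|u_n-1\|\to0$ of Theorem \ref{MT}(2) does not extend to all aperiodic automorphisms. Let $A$ have a unique trace. By Theorem \ref{Ex}, some aperiodic $\af$ extends to an inner automorphism $\Ad W$ of $R$. The number $|\tau(W)|$ is preserved by the relation in Theorem \ref{MT}(2). But $|\tau(xW)|$ is not constant for $x\in U_0(A)$, although $\Ad x\circ\af$ is strongly asymptotically unitarily equivalent to $\af$ and $S(\Ad x\circ\af)\cong S(\af)$.
\end{rem}

\end{document}
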